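\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newcommand{\Gc}{\check G}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ggr}{\mathbb G_{\mathrm{gr}}}
\newcommand{\LL}{\mathbb L}
\newcommand{\EE}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\TT}{\mathbb T}
\newcommand{\VV}{\mathbb V}
\newcommand{\PP}{\mathbb P}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
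\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PGSp}{\mathrm{PGSp}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sdet}{sdet}
\DeclareMathOperator{\res}{res}

\title{Higher Period Integrals beyond Spherical Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Liu and Wang expressed the central derivatives of a symplectic $L$-function over a function field through a Clifford action on the geometric period of a Hecke eigensheaf. Their theorem concerns strongly tempered spherical varieties and assumes a local conjecture of Ben-Zvi--Sakellaridis--Venkatesh. We prove an unconditional version for every variety $X=Y\times^HG$ with $H$ split connected reductive, spherical or not, in every characteristic and for every Langlands parameter. If $X$ is tempered, we construct a reductive subgroup $\Gc_X\subset\Gc$ and a symplectic representation $S_X$ of it, and we prove the higher period formula for the $L$-function of $S_X$ whenever the period converges absolutely. If $X$ is not tempered, every such period vanishes. The main step is the non-degeneracy of the Poisson bracket on the degree one part of the Plancherel algebra. Among the new cases are exterior cube and spin $L$-functions.
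\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}

\subsubsection{Periods and derivatives of $L$-functions}
Yun and Zhang \cite{YZ} found that, over a function field, the central derivatives of all orders of certain $L$-functions for $\PGL_2$ are intersection numbers on stacks of shtukas. Liu and Wang \cite{LW} explained the appearance of derivatives within the relative Langlands duality of \cite{BZSV}. Let $X$ be a $G$-variety whose dual is a symplectic representation $K$ of $\Gc$, and let $\LL_\sigma$ be a Hecke eigensheaf for a local system $\sigma$ on a curve $C$. By \cite[Theorem 1.2]{LW}, the Clifford algebra of $H^1(C,K_\sigma)$ acts on the geometric period $\int_X\LL_\sigma$. By \cite[Theorem 1.4]{LW}, the Frobenius traces of products of $r$ generators form a tensor whose norm is proportional to the $r$-th central derivative of the normalized $L$-function of $K_\sigma$. Wang \cite{W1} related these tensors to special cycles.

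\subsubsection{The hypotheses}
These theorems assume the following.
\begin{enumerate}[(a)]
\item $T^*X$ is hyperspherical and strongly tempered. In particular, $X$ is spherical.
\item The Plancherel algebra of $X$ is the one conjectured in \cite[\S8.5]{BZSV}.
\item The genus of $C$ is not $1$.
\item For the formula, $H^0(C,K_\sigma)=0$ and $\int_X\LL_\sigma$ is finite-dimensional.
\end{enumerate}
Liu \cite{Liu} has removed (c). Hypothesis (b) holds for the Rankin--Selberg and Gross--Prasad periods \cite{BFGT,BFT}, and Chen and Wang \cite{CW} have studied the Clifford module of the latter in the de Rham setting. Outside (a), Wang \cite{W2} obtained a Clifford action in the group case from the derived Satake equivalence. All these Clifford actions start from a description of the whole Plancherel algebra.

\subsubsection{Beyond spherical varieties}
We remove (a) and (b), and we replace (d) by absolute convergence. No description of the whole Plancherel algebra is needed. Its parts of degree $0$ and $1$ suffice, and we show that they have the structure predicted in \cite{BZSV} even when $X$ is not spherical.

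\subsection{Main result: a general formulation}
Let $C$ be a smooth projective geometrically connected curve over $\Fq$, of any genus $g$. Let $H\subset G$ be split connected reductive groups over $\Fq$, let $Y$ be a finite-dimensional representation of $H$, and put
\[X=Y\times^HG.\]
The varieties considered in \cite[\S2.6]{LW} have this form. As there, we suppose that $\det Y$ extends to a character $\eta$ of $G$. One can always arrange this by embedding $H$ in $G\times\Gm$ through $\det Y$. The coefficient field is $k=\overline{\mathbb Q}_\ell$.

\subsubsection{Local result}
For a coweight $\nu$ of $H$, put
\begin{equation}\label{eq:d}
d(\nu)=d_G(\nu)-2d_H(\nu)+\sum_{w}|\langle w,\nu\rangle|,\qquad d_G(\nu)=\langle2\rho_G,\nu^+\rangle .
\end{equation}
Here $\nu^+$ is the $G$-dominant conjugate of $\nu$, the number $d_H(\nu)$ is defined in the same way for $H$, and $w$ runs over the weights of $Y$ with multiplicity. We call $X$ \emph{tempered} if $d\geq0$. For $Y=0$ this is the inequality of Benoist and Kobayashi \cite{BK}. Let $A=\bigoplus_jA^j$ be the Plancherel algebra with loop rotation, normalized as in \S\ref{sec:def}.

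\begin{thm}\label{thm:local}
Let $X$ be tempered. There are a reductive subgroup $\Gc_X\subset\Gc$, possibly disconnected, and a finite-dimensional symplectic representation $(S_X,\omega)$ of $\Gc_X$ such that
\[A^{<0}=0,\qquad A^0\cong\cO(\Gc/\Gc_X),\qquad A^1\cong\Ind_{\Gc_X}^{\Gc}S_X,\]
and the Poisson bracket $A^1\times A^1\to A^0$ is induced by $\omega$. For each dominant $\lambda$,
\begin{equation}\label{eq:mult}
\dim V_\lambda^{\Gc_X}=\#\{\nu:\nu^+=\lambda,\ d(\nu)=0\},\qquad
\dim\Hom_{\Gc_X}(V_\lambda,S_X)=\#\{\nu:\nu^+=\lambda,\ d(\nu)=1\},
\end{equation}
where $\nu$ runs over the dominant coweights of $H$. In particular, if $d(\nu)>0$ for all $\nu\ne0$, then $\Gc_X=\Gc$ and $S_X=\bigoplus_{d(\nu)=1}V_{\nu^+}$.
\end{thm}

\subsubsection{Geometric result}
The stack $\Bun_G^X$ classifies an $H$-bundle $\cE$ on $C$ with a section of $Y_\cE$. Let $\pi:\Bun_G^X\to\Bun_G$ be the projection. For a $\Gc$-local system $\sigma$ and a Hecke eigensheaf $\LL_\sigma$ in the sense of \cite[\S6.1]{LW}, consider the graded super vector space
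\[P=\int_X\LL_\sigma:=H^*_c\big(\Bun_G^X,\pi^*\LL_\sigma\langle\deg Y_\cE\rangle\big).\]
The shift and twist $\langle\deg Y_\cE\rangle$ places the center at $s=1/2$. It is absent when $Y=0$.

For tempered $X$, let $Z_\sigma\subset\Gc/\Gc_X$ be the fixed scheme of the geometric monodromy of $\sigma$. Its $k$-points are the reductions $\tau$ of $\sigma$ to $\Gc_X$. The space $M_\tau=H^*(C,S_{X,\tau})\langle1\rangle$ is a symplectic super vector space. Its Clifford superalgebra $\Cl(M_\tau)$ is the tensor product of the Clifford algebra of $H^1$ and the Weyl algebra of $H^0\oplus H^2$.

\begin{thm}\label{thm:geo}
Let $\sigma$ and $\LL_\sigma$ be arbitrary.
\begin{enumerate}
\item If $X$ is not tempered, then $P$ is either zero or unbounded both above and below.
\item If $X$ is tempered, then $\cO(Z_\sigma)$ acts on $P$ in degree zero, and $\Cl(M_\tau)$ acts on the generalized eigenspace $P_\tau$ for each $\tau\in Z_\sigma(k)$. In particular, if $\Gc_X=\Gc$, then $\Cl(M_\sigma)$ acts on $P$.
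\end{enumerate}
\end{thm}

\subsubsection{Arithmetic result}
Now let $\sigma$ be a Weil local system and $\LL_\sigma$ a Weil eigensheaf, so that Frobenius $F$ acts on $P$. Fix $k\cong\mathbb C$. We call $P$ \emph{summable} if it is bounded above, its graded pieces are finite-dimensional, and the sum of the absolute values of all eigenvalues of $F$ is finite. Finite-dimensional periods are summable. By \cite[Theorem 4.2]{Sun}, $P$ is also summable if $\pi^*\LL_\sigma$ is a bounded constructible complex over $\Fq$ that vanishes outside an open substack of finite type. In that case the supertrace $\tr(F,P)$ is the numerical period.

For a reduction $\tau$ of $\sigma$ as a Weil local system, define $z_{\tau,r}\in(M_\tau^{\otimes r})^*$ by
\[z_{\tau,r}(m_1\otimes\cdots\otimes m_r)=\tr(m_1\cdots m_rF,\,P_\tau).\]
Let $\omega_r$ be the induced bilinear form on $(M_\tau^{\otimes r})^*$, with the signs of \eqref{eq:omegar}.

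\begin{thm}\label{thm:arith}
Suppose that $P$ is summable and non-zero. Then $X$ is tempered, and $\tr(F,P)=\sum_\tau z_{\tau,0}$, where $\tau$ runs over the Weil reductions of $\sigma$ with $P_\tau\neq0$. For each such $\tau$, the traces defining $z_{\tau,r}$ converge absolutely, $L(S_{X,\tau},s)$ is regular at $s=1/2$, and
\begin{equation}\label{eq:main}
\omega_r(z_{\tau,r},z_{\tau,r})=\beta_\tau\,(-1)^{r/2}(\log q)^{-r}\Big(\frac d{ds}\Big)^r\Big|_{s=0}\Big(q^{(g-1)\dim(S_X)s}L(S_{X,\tau},s+1/2)\Big)
\end{equation}
for all $r\geq0$. The constant $\beta_\tau$ is given by \eqref{eq:beta} and does not depend on $r$. Both sides vanish for odd $r$.
\end{thm}

The case $r=0$ has the following consequence.

\begin{cor}\label{cor:nonvan}
If $P$ is summable and $\tr(F,P)\ne0$, then $X$ is tempered and $\sigma$ has a Weil reduction $\tau$ to $\Gc_X$ with $L(S_{X,\tau},1/2)\neq0$.
\end{cor}

\begin{remark}
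Under (a) and (b) we have $(\Gc_X,S_X)=(\Gc,K)$, so these results contain \cite[Theorems 1.2 and 1.4]{LW}; see \S\ref{sec:compare}. As in those theorems, the constant is not evaluated, and it may vanish. We do not determine the algebra $A$ beyond degree one, and we do not treat Whittaker twists.
\end{remark}

\subsection{Example: non-spherical periods}
The following spaces $X=H\backslash G$ are not spherical, and they have $\Gc_X=\Gc$ (see \S\ref{sec:nonsph}).
\[
\begin{array}{c|c|c|c}
G&H&\Gc&S_X\\\hline
\SO_{2n+1}\ (n\geq2)&\SO_{n+1}&\Sp_{2n}&\text{standard}\\
\PGL_6&(\Sp_4\times\Sp_2)/\mu_2&\mathrm{SL}_6&\text{exterior cube}\\
\PGSp_{10}&(\Sp_4\times\Sp_4\times\Sp_2)/\mu_2&\mathrm{Spin}_{11}&\text{spin}
\end{array}
\]
Thus \eqref{eq:main} and Corollary \ref{cor:nonvan} apply to these $L$-functions, of degrees $2n$, $20$ and $32$.

\subsection{Outline of the proof}

\subsubsection{Linear algebra}
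In \S\ref{sec:lin} we extend the norm formula for Kolyvagin systems of \cite[\S3]{LW} to Clifford superalgebras. The proof writes the norm as a single trace, as suggested by a remark in \cite[\S3.3]{LW}. Such superalgebras also occur in Chaban's work on Eisenstein series \cite{Cha}.

\subsubsection{The Plancherel algebra and commutator relations}
In \S\ref{sec:pl} we compute the graded dimension of $A$ and check the local assumptions needed for the commutator relation of \cite{LW,Liu}. This is close to the treatment of Coulomb branches in \cite{BFN1,BFN2} and \cite[\S8]{BZSV}.

\subsubsection{Non-degeneracy}
The heart of the paper is \S\ref{sec:nondeg}. We restrict the Hecke translates of the basic object to a finite-dimensional slice of the loop space, where temperedness becomes semismallness. The local hard Lefschetz theorem of Bernstein and Lunts \cite[\S14]{BL} then shows that the \emph{product} on $A$ gives perfect pairings in degrees $0$ and $1$. What we need is the \emph{commutator}. We identify the two pairings in degree $1$ by letting $A$ act on the period sheaf of $\PP^1$. Perfectness in degree $0$ produces $\Gc_X$, in the Tannakian spirit of \cite{GN}.

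Non-degeneracy is suggested by physics. The number $d(\nu)/2$ is the dimension of a monopole operator, and operators of dimension $1/2$ should be free fields \cite{GW}. For ordinary Coulomb branches over $\mathbb C$, the bracket in degree one is studied in \cite[Theorem 3.10]{SL}.

\subsubsection{Higher period integrals}
In \S\ref{sec:global} we localize the period at a reduction $\tau$, make the bracket constant in a formal neighborhood of $\tau$, and deduce Theorems \ref{thm:geo} and \ref{thm:arith}. The examples are worked out in \S\ref{sec:ex}.

\section{Notations and conventions}

\subsection{Sheaves}
We use the sheaf theory and the sign conventions of \cite[\S\S2, 4.1]{LW}. Thus $\langle n\rangle$ combines the shift $[n]$, the twist $(n/2)$ and $n$ changes of parity, while $\tr$ and $\sdet$ are the supertrace and superdeterminant. Cohomology and morphisms are taken over $\overline{\mathbb F}_q$. We write $\Hom^j(\cK,\cK')$ for the space of morphisms $\cK\to\cK'\langle j\rangle$, and a subscript indicates equivariance. We omit Tate twists where Frobenius plays no role.

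\subsection{Lie theory}\label{sec:lie}
Fix split maximal tori $T_H\subset T$. The Schubert cells $\Gr_G^\lambda$ and $\Gr_H^\nu$ have dimensions $d_G(\lambda)$ and $d_H(\nu)$. We identify the fiber of the Hecke correspondence for $V_\lambda$ with $\Gr_G^{\leq\lambda}$. The opposite convention gives the same formulas, because $d(-\nu)=d(\nu)$. Let $|\cdot|$ be a $W_G$-invariant Euclidean norm on $X_*(T)_{\mathbb R}$.

The roots of $G$ and the weights of $Y$ cut the dominant chamber of $H$ into finitely many rational polyhedral cones, which we call \emph{linearity cones}. On each of them $d$ and $d_G$ are linear, and the lattice points form a finitely generated monoid.

\subsection{The variety}\label{sec:var}
The quotient $X_0=H\backslash G$ is affine, with base point $x_0$, and $X\to X_0$ is a vector bundle. Let $\Ggr=\Gm$ scale its fibers. Choose a $G\times\Ggr$-equivariant closed embedding $X\subset\VV_0\oplus\VV_1$, where $\VV_e$ is a representation of $\Ggr$-weight $e$. Then $X_0\subset\VV_0$, and $X$ is a subbundle of $X_0\times\VV_1$. Put
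\[\HH=H\times\Ggr\times\Gm^{\mathrm{rot}},\qquad\TT=T_H\times\Ggr\times\Gm^{\mathrm{rot}},\qquad R=H^*(B\HH)=H^*(BH)[\hbar',\hbar],\]
where $\Gm^{\mathrm{rot}}$ is loop rotation, with parameter $\hbar$. Let $\gamma:\Gm\to\Ggr\times\Gm^{\mathrm{rot}}\subset\HH$ be the cocharacter that has weight $1$ on $\VV_1$ and weight $2$ on the loop variable $t$. It acts on $\VV_et^i$ with weight $e+2i$. We write $H^*(B\Gm)=k[\varepsilon]$.

For a $G$-bundle, let $\deg_\eta$ be the degree of the line bundle given by $\eta$. For irreducible $V$, let $n_V$ be the increase of $\deg_\eta$ under a modification of type $V$. It depends additively on the central character of $V$.

\section{Linear algebra: Kolyvagin systems for Clifford superalgebras}\label{sec:lin}
This section derives the norm formula from the existence of a module.
\begin{itemize}
\item In \S\ref{sec:linset}, we fix the setting and the signs.
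\item In \S\ref{sec:linL}, we prove the formula.
\end{itemize}

\subsection{Setting}\label{sec:linset}
Let $M=M^{-1}\oplus M^0\oplus M^1$ be finite-dimensional, with $M^0$ odd and $M^{\pm1}$ even. Let $\omega$ be a non-degenerate form of degree zero with $\omega(m',m)=-(-1)^{|m||m'|}\omega(m,m')$. The algebra $\Cl(M)$ is generated by $M$ subject to
\[mm'-(-1)^{|m||m'|}m'm=\omega(m,m').\]
Choose homogeneous bases with $\omega(e_i,e^j)=\delta_{ij}$. For $z,z'\in(M^{\otimes r})^*$, put
\begin{equation}\label{eq:omegar}
\omega_r(z,z')=\sum_{i_1,\dots,i_r}(-1)^{o(o-1)/2}\,z(e_{i_1}\otimes\cdots\otimes e_{i_r})\,z'(e^{i_1}\otimes\cdots\otimes e^{i_r}),
\end{equation}
where $o$ is the number of odd vectors among $e_{i_1},\dots,e_{i_r}$. For $M=M^0$ this is the form of \cite[\S3.3]{LW}.

Let $F$ be a graded isometry of $M$. Assume that $\dim M^0$ is even and $\det(F|M^0)=1$. Then $F|M^0$ lies in a Borel subgroup of $\SO(M^0)$, so it preserves a maximal isotropic subspace $L$. Put $\fl=L\oplus M^1$ and
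\[\Lambda(s)=q^{ns}\sdet(1-q^{-s}F,M)^{-1},\qquad n=\tfrac12\dim M^0-\dim M^1 .\]

\subsection{Relation to $L$-functions}\label{sec:linL}

\begin{prop}\label{prop:koly}
Let $Q\neq0$ be a summable graded super $\Cl(M)$-module with a compatible even automorphism $F$ of degree zero. Then the traces $z_r(m_1\otimes\cdots\otimes m_r)=\tr(m_1\cdots m_rF,Q)$ converge absolutely, $\Lambda$ is even and regular at $0$, and
\[\omega_r(z_r,z_r)=\beta\,(-1)^{r/2}(\log q)^{-r}\Lambda^{(r)}(0)\qquad(r\geq0).\]
Here, with $Q^\fl$ the subspace killed by $\fl$,
\begin{equation}\label{eq:beta}
\beta=\tr(F,Q^\fl)^2\sdet(-F,M/\fl)^{-1}.
\end{equation}
\end{prop}

\begin{proof}
Let $\mathsf S=\Cl(M)/\Cl(M)\fl$, with its natural action of $F$. It is the tensor product of $\Sym M^{-1}$ and the spinor module of $M^0$. Since $Q$ is bounded above, $\fl$ acts locally nilpotently. By the algebraic Stone--von Neumann theorem, the $F$-equivariant map $\mathsf S\otimes Q^\fl\to Q$ is bijective.

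Summability therefore forces the eigenvalues of $F$ on $M^{-1}$ to have absolute value less than some $\theta<1$. So $\Lambda$ is regular at $0$. The trace of $m_1\cdots m_rF$ on the part of $\mathsf S$ of degree $-i$ is $O(\theta^i)$ times a polynomial in $i$. This gives convergence, and reduces the formula to the case $Q=\mathsf S$.

Let $\Omega=\sum_ie_i\otimes e^i$ act on $\mathsf S\otimes\mathsf S$. By the Koszul sign rule, $\omega_r(z_r,z_r)=\tr(\Omega^r(F\otimes F))$. The operator $\Omega$ commutes with $F\otimes F$. It kills $1\otimes1$, because it lies in $\fl\otimes M+M\otimes\fl$. It satisfies
\[[\Omega,m\otimes1]=(-1)^{|m|}\,1\otimes m,\qquad[\Omega,1\otimes m]=-(-1)^{|m|}\,m\otimes1.\]
Filter $\mathsf S\otimes\mathsf S$ by the number of generators. The associated graded is the super symmetric algebra of $(M/\fl)\otimes k^2$, and $\Omega$ acts on it as the derivation induced by an operator on $k^2$ with eigenvalues $\pm\sqrt{-1}$. Hence, for small $s$ and $x=s\log q/\sqrt{-1}$,
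\[\sum_{r\geq0}\omega_r(z_r,z_r)\frac{x^r}{r!}=\sdet(1-q^sF,M/\fl)^{-1}\sdet(1-q^{-s}F,M/\fl)^{-1}.\]
The eigenvalues of $F$ on $\fl$ are inverse to those on $M/\fl$, and $1-\alpha q^s=-\alpha q^s(1-\alpha^{-1}q^{-s})$. So the right side, which is even in $s$, equals $\sdet(-F,M/\fl)^{-1}\Lambda(s)$. Now compare Taylor coefficients.
\end{proof}

\section{The Plancherel algebra and commutator relations}\label{sec:pl}
In this section $X$ need not be tempered.
\begin{itemize}
\item In \S\ref{sec:def}, we define the algebra $A$.
\item In \S\ref{sec:deg}, we compute its graded dimension and construct its bracket.
\item In \S\ref{sec:ltg}, we state the results that we use from \cite{LW,Liu}.
\end{itemize}

\subsection{Definition}\label{sec:def}
We apply \cite[\S4.3]{LW} to the group $G\times\Ggr$, using only Hecke operators of $G$. Let $D$ be the formal disc, let $\cX=LX/(L^+(G\times\Ggr)\rtimes\Aut D)$, and let $\delta$ be the constant sheaf on $L^+X$, regarded as a sheaf on $\cX$. The formula $V\star\cK=\IC_V*\cK\langle n_V\rangle$, for irreducible $V$, defines an action of $\Rep(\Gc)$ on sheaves on $\cX$. For $V=V_\lambda$, the stalk at a loop $x$ is
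\begin{equation}\label{eq:stalk}
(V\star\cK)_x=\Gamma(\Gr_G^{\leq\lambda},\IC_\lambda\otimes f_x^*\cK)\langle n_V\rangle,\qquad f_x(g)=xg.
\end{equation}
Put
\[A_V^j=\Hom^j(V\star\delta,\delta),\qquad A^j=\bigoplus_\lambda V_\lambda\otimes A^j_{V_\lambda},\]
so that $A_V^j=\Hom_{\Gc}(V,A^j)$. Composition makes $A$ a graded $\Gc$-algebra over $k[\hbar',\hbar]$, with $A^{\Gc}=R$. Apart from the regrading by $n_V$ and the extra parameter $\hbar'$, it is the cohomology of the algebra $\mathrm{PL}_{X,\hbar}$ of \cite{BZSV,LW}.

By adjunction, $b\in A_{V^*}^j$ corresponds to some $b^\flat\in\Hom^j(\delta,V\star\delta)$. For $a\in A^i_V$ and dual bases $v_l,v_l^*$, put
\[(a\,|\,b)=\sum_la(v_l)b(v_l^*)=a\circ b^\flat\in R^{i+j}.\]

\subsection{Degrees and the bracket}\label{sec:deg}
Fix $V=V_\lambda$ and a large integer $N$. Put $E=\bigoplus_{0\leq i<N}Yt^i\subset L^+X$.

\begin{prop}\label{prop:deg}
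\begin{enumerate}
\item Restriction identifies $A_V$ with $\Hom^*_\HH((V\star\delta)|_E,k_E)$. This is a free $R$-module, concentrated in degrees of one parity. For a connected subgroup $\HH'\subset\HH$, the corresponding $\HH'$-equivariant group is $A_V\otimes_RH^*(B\HH')$.
\item We have $\dim A_V^j=\dim A_{V^*}^j<\infty$. If $\nu^+=\lambda$, then $A_V^{d(\nu)}\neq0$.
\item Let $X$ be tempered. Then $A^j=0$ for $j<0$. For $j=0,1$, Frobenius acts trivially on $A_V^j$, and $\dim A_V^j$ is the number of dominant coweights $\nu$ of $H$ with $\nu^+=\lambda$ and $d(\nu)=j$.
\end{enumerate}
\end{prop}

\begin{proof}
We have $L^+X/L^+G=L^+Y/L^+H$. For $y\in Y[[t]]$, the loop $yg$ is regular exactly when $g\in\Gr_H$ and $y$ lies in the lattice $\Lambda_g\subset Y((t))$ defined by $g$. For large $N$, all the lattices with $g\in\Gr_H\cap\Gr_G^{\leq\lambda}$ contain $t^NY[[t]]$. So $(V\star\delta)|_{L^+Y}$ is pulled back from $Y[[t]]/t^N\cong E$. Pro-unipotent groups and affine spaces do not affect the morphisms in question, which gives the first assertion.

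The complex $(V\star\delta)|_E$ is the direct image of $\IC_\lambda\langle n_V\rangle$ from $\{(y,g):y\in E\cap\Lambda_g\}$. Stratify this space by the condition $g\in\Gr_H^\nu$, for the finitely many dominant $\nu$ with $\nu^+\leq\lambda$. The stratum of $\nu$ is a vector bundle over $\Gr_H^\nu$ of rank
\[\dim E-\tfrac12\Big(\sum_w|\langle w,\nu\rangle|-n_V\Big).\]
On it, $\IC_\lambda$ has constant cohomology sheaves, in degrees $-d_G(\nu)-2i$ with $i\geq0$. Call their ranks $c_{\nu,i}$. Then $c_{\nu,0}=1$ if $\nu^+=\lambda$, and $c_{\nu,0}=0$ otherwise. By duality for smooth varieties, the pair $(\nu,i)$ contributes to $A_V^j$ the group
\begin{equation}\label{eq:contrib}
H_\HH^{\,j-d(\nu)-2i}(\Gr_H^\nu)^{\oplus c_{\nu,i}} .
\end{equation}
Now $\Gr_H^\nu$ is an affine bundle over a partial flag variety, and $d(\nu)\equiv d_G(\lambda)+n_V\pmod2$. So all contributions are free over $R$ and have the same parity, and all connecting maps vanish. The same holds for $\HH'$. This proves (1). It also proves (2), since negating $\nu$ matches the contributions for $V$ and $V^*$.

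If $d\geq0$ and $j\leq1$, only $i=0$, $\nu^+=\lambda$ and $d(\nu)=j$ contribute. The strata with $\nu^+=\lambda$ are open, because $|\nu|$ is maximal on them and increases strictly with the dominance order of $H$. So restriction to these strata identifies $A_V^j$ with a direct sum of groups $H^0_\HH(\Gr_H^\nu)=k$, compatibly with Frobenius. This proves (3).
\end{proof}

\begin{lemma}\label{lem:comm}
The algebra $A/\hbar A$ is commutative.
\end{lemma}

\begin{proof}
Let $a\in A_V^i$ and $b\in A_W^j$. Placing them at the two legs gives two compositions over $C^2$, in the semi-local setting of \cite[\S4.4]{LW}. We use three facts from \cite[\S4.6.4]{LW}, whose proofs make no assumption on the Plancherel algebra or the genus. First, the two compositions agree off the diagonal, so their difference is a Gysin image from the diagonal. Second, the restriction of a Gysin image to the diagonal is a multiple of $c_1(T_C)$. Third, the two compositions restrict on the diagonal to the pull-backs of $ab$ and $ba$.

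Restrict further to one point of $C$, where $c_1(T_C)$ vanishes. We find that $ab-ba$ becomes zero when loop rotation is forgotten. By Proposition \ref{prop:deg}(1), it is divisible by $\hbar$.
\end{proof}

Since $A$ has no $\hbar$-torsion, we may define $\{a,b\}=(ab-ba)/\hbar$. If $X$ is tempered, then $A^0$ commutes with $A^0\oplus A^1$ for degree reasons. So $A^0$ is commutative, and $\{\ ,\ \}:A^1\times A^1\to A^0$ is alternating and $A^0$-bilinear.

\subsection{Local-to-global}\label{sec:ltg}
Let $\cL$ be a line bundle on $C$. Restricting the period sheaf of $G\times\Ggr$ to $\Bun_G\times\{\cL\}$ amounts to using sections of $Y_\cE\otimes\cL$. Let $\cP$ be this restriction, twisted by $\langle\deg_\eta\rangle$. We take $\cL=\cO$ except in \S\ref{sec:P1}. Write $T_V\cP$ and $T_{V,W}\cP$ for the Hecke transforms, on $\Bun_G\times C$ and $\Bun_G\times C^2$.

The construction of \cite[\S4.4]{LW} pulls a sheaf on $\cX$ back to the stack of bundles with a section that is regular off a moving point, and then pushes it to $\Bun_G\times C$. After the same restriction and twist, we get a functor $\Phi$ that commutes with Hecke operators at the moving point and sends $\delta$ to $\cP\boxtimes k_C$. So $a\in A_V^i$ gives
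\[\Phi(a):T_V\cP\to\cP\boxtimes k_C\langle i\rangle .\]
For $z\in R$, the map $\Phi(z)$ is induced by cup product with the characteristic class $z$ on $\Bun_G^X\times C$.

For $a\in A_V^i$ and $b\in A_W^j$, let $\Phi_{12}(a,b):T_{V,W}\cP\to\cP\boxtimes k_{C^2}\langle i+j\rangle$ be the map that applies $\Phi(b)$ at the second leg and then $\Phi(a)$ at the first. Let $\Phi_{21}(a,b)$ be the composition in the other order. On the diagonal $\Delta$ we have, by construction,
\begin{equation}\label{eq:diag}
\Delta^*\Phi_{12}(a,b)=\Phi(ab).
\end{equation}

\begin{thm}[Liu--Wang, Liu]\label{thm:comm}
As morphisms from the direct image of $T_{V,W}\cP$ on $\Bun_G$ to $\cP\langle i+j-4\rangle$,
\[\int_{C^2}\Phi_{12}(a,b)-\int_{C^2}\Phi_{21}(a,b)=\int_C\Phi(\{a,b\})\circ\Delta^* .\]
\end{thm}

This is \cite[Conjecture 4.45]{LW}, which is the main theorem of \cite{Liu}. Its hypotheses are that multiplication by $\hbar$ is injective and that $ab-ba$ is divisible by $\hbar$. We have just verified both. We use the theorem only for tempered $X$ and $i,j\leq1$. In that range, the case $g\neq1$ is already \cite[Theorem 4.47]{LW}.

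\section{Non-degeneracy of the Clifford relations}\label{sec:nondeg}
This section proves Theorem \ref{thm:local} and its counterpart for non-tempered varieties.
\begin{itemize}
\item In \S\ref{sec:slice}, we pass to a finite-dimensional slice.
\item In \S\ref{sec:HL}, we show that the product pairing is perfect in degrees $0$ and $1$.
\item In \S\ref{sec:P1}, we compare it with the bracket.
\item In \S\ref{sec:dual} and \S\ref{sec:nontemp}, we draw the conclusions.
\end{itemize}

\subsection{A slice in the loop space}\label{sec:slice}
Fix $V=V_\lambda$ and a large $N$. Put
\[\EE_-=\bigoplus_{-N\leq i<0}(\VV_0\oplus\VV_1)t^i,\qquad\EE_+=\bigoplus_{0\leq i<N}\VV_1t^i,\qquad\EE=\EE_-\oplus\EE_+ .\]
The weights of $\gamma$ are negative on $\EE_-$ and positive on $\EE_+$. The closed subscheme
\[\cS=\{\xi\in\EE:x_0+\xi\in LX\}\]
is $\HH$-stable, and its regular loops form $\cS\cap\EE_+=E$. For a sheaf $\cK$ on $\cX$, let $\res\cK$ be $\cK|_\cS\langle\dim E\rangle$, extended by zero to an $\HH$-equivariant complex on $\EE$. Then $\res\delta=\delta_E:=k_E\langle\dim E\rangle$. Put $\cF=\res(V\star\delta)$.

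\begin{prop}\label{prop:slice}
\begin{enumerate}
\item The complex $\cF$ is pure and Verdier self-dual.
\item Let $h\geq0$ be an integer such that $d(\nu)\geq-2h$ whenever $d_G(\nu)\leq2d_G(\lambda)$. Then $\cF$ lies in perverse degrees $[-h,h]$. In particular, $\cF$ is perverse if $X$ is tempered.
\item The functor $\res$ induces bijections
\[\Hom^*(V\star\delta,\delta)\to\Hom_\HH^*(\cF,\delta_E),\qquad\Hom^*(\delta,V\star\delta)\to\Hom_\HH^*(\delta_E,\cF).\]
\end{enumerate}
\end{prop}

\begin{proof}
(1) By base change, $\cF$ is the direct image of $\IC_\lambda\langle n_V+\dim E\rangle$ under the proper map
\[p:\widetilde\cS=\{(\xi,g)\in\cS\times\Gr_G^{\leq\lambda}:(x_0+\xi)g\in L^+X\}\longrightarrow\cS .\]
The condition on $g$ bounds the pole of $\xi$ at $0$, so the bound $i\geq-N$ is automatic for large $N$. The $\VV_0$-component of $x_0+\xi$ is a map $\PP^1\setminus0\to X_0$ with value $x_0$ at $\infty$. By Beauville--Laszlo gluing, $\widetilde\cS$ therefore classifies:
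\begin{itemize}
\item an $H$-bundle $\cE$ on $\PP^1$, framed at $\infty$;
\item a modification $\cG$ of the induced $G$-bundle $\cE_G$ at $0$, such that $\cG$ is trivial and $\cE_G$ is in position $\leq\lambda$ relative to $\cG$;
\item a section of $Y_\cE((N-1)\infty)$.
\end{itemize}
The trivialization of $\cG$ is determined by the framing. Let $\cB$ classify the first two data. It is of finite type and independent of $N$. The stack of framed $H$-bundles is smooth of dimension $0$, and triviality is an open condition. So $\cB$ is open in a bundle of Schubert varieties over this stack, and $\IC_\lambda$ pulls back to $\IC_\cB$. As $\deg Y_\cE=n_V$, the map $\widetilde\cS\to\cB$ is a vector bundle of rank $\varrho=\dim E+n_V$ for large $N$. Hence $\cF=p_*\IC_{\widetilde\cS}$, which proves (1).

(2) The preimage $\widetilde\cS^\mu$ of $\Gr_G^\mu$ is empty or of dimension $D_\mu=d_G(\mu)+\varrho$. A point of $\widetilde\cS^\mu\times_\cS\widetilde\cS^\mu$ consists of the following successive choices.
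\begin{itemize}
\item A framed $H$-bundle $\cE_1$. This has dimension $0$.
\item A modification $\cE_2$ of $\cE_1$ at $0$, of some type $\nu$. This has dimension $d_H(\nu)$.
\item A modification $\cG$ relative to which both $G$-bundles are in position $\mu$. By semismallness of convolution \cite[Lemma 4.4]{MV}, this has dimension at most $d_G(\mu)-d_G(\nu)/2$. In particular, $d_G(\nu)\leq2d_G(\lambda)$.
\item A section of $(Y_{\cE_1}\cap Y_{\cE_2})((N-1)\infty)$. The pairs $(\cE_1,\cE_2)$ form a bounded family, so for large $N$ this has dimension $\varrho-\frac12\sum_w|\langle w,\nu\rangle|$.
\end{itemize}
The total is at most $D_\mu-d(\nu)/2\leq D_\mu+h$. So the locus over which $\widetilde\cS^\mu\to\cS$ has fibers of dimension $\geq f$ has dimension at most $D_\mu+h-2f$. On $\widetilde\cS^\mu$, the complex $\IC_{\widetilde\cS}$ lies in degrees $\leq-D_\mu$. This stratum can thus contribute to $\mathcal H^i(\cF)$ only where $2f\geq i+D_\mu$, which is a locus of dimension at most $h-i$. Hence $\cF$ lies in perverse degrees $\leq h$, and self-duality gives the other bound.

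(3) The first bijection is Proposition \ref{prop:deg}(1). By self-duality and Proposition \ref{prop:deg}(2), the source and target of the second map have the same finite dimension in each degree. It remains to prove injectivity. Let $b\in A_{V^*}$, and suppose that the $\TT$-equivariant stalk of $b^\flat$ at $x_0$ is zero. We show that $b=0$.

The morphism $b$ factors through $V^*\star b^\flat$. By \eqref{eq:stalk}, the stalk of the latter at $x_0$ is induced by $f_{x_0}^*b^\flat$ on a Schubert variety. After inverting the non-zero homogeneous elements of $H^*(B\TT)$, we may compute it on the $\TT$-fixed locus. The source $f_{x_0}^*\delta$ is supported on $\Gr_H$, whose fixed points are the $t^\nu$ with $\nu\in X_*(T_H)$. The component of $\Gr_G^\TT$ through $t^\nu$ is its orbit under the centralizer $Z_G(T_H)$. This orbit is a point, since $\nu$ is central in $Z_G(T_H)$.

Now $x_0t^\nu=x_0$. So the stalk of $f_{x_0}^*b^\flat$ at $t^\nu$ is the stalk of $b^\flat$ at $x_0$, twisted by the automorphism of $\TT$ given by conjugation by $t^\nu$. It is therefore zero, and the stalk of $b$ at $x_0$ is torsion. Since $E^\TT=\{0\}$, localization shows that $b$ is torsion in $A_{V^*}\otimes_RH^*(B\TT)$. This module is free and contains $A_{V^*}$, so $b=0$.
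\end{proof}

By self-duality, the change of group in Proposition \ref{prop:deg}(1) applies to $\Hom^*_\HH(\delta_E,\cF)$ as well.

\subsection{Hard Lefschetz}\label{sec:HL}
The next lemma is a hyperbolic form of the local hard Lefschetz theorem of \cite[\S14]{BL}.

\begin{lemma}\label{lem:HL}
Let $\EE=\EE_-\oplus\EE_+$ be a representation of $\Gm$, with negative weights on $\EE_-$ and positive weights on $\EE_+$. Let $E\subset\EE_+$ be a subrepresentation. Let $\cF$ be a pure equivariant perverse sheaf on $\EE$ whose support meets $\EE_+$ inside $E$. Let $j\geq0$, and suppose that $\Hom^i_{\Gm}(\cF,\delta_E)=0$ for $i<j$. Then composition is a perfect pairing
\[\Hom^j_{\Gm}(\cF,\delta_E)\times\Hom^j_{\Gm}(\delta_E,\cF)\to k\varepsilon^j .\]
\end{lemma}

\begin{proof}
Let $c$ be the codimension of $E$ in $\EE_+$. Both the $*$- and the $!$-restriction of $\cF$ to $\EE_+$ are supported on $E$. So the Gysin map $\delta_E\to\delta_{\EE_+}[c]$ and the restriction map $\delta_{\EE_+}\to\delta_E[c]$ identify the two graded groups with those for $\delta_{\EE_+}$, shifting degrees by $c$. The pairing is multiplied by the Euler class of $\EE_+/E$, which is a non-zero multiple of $\varepsilon^c$. We may thus assume that $E=\EE_+$.

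The Fourier--Deligne transform along $\EE_+$ is an equivalence of equivariant categories. It preserves perversity and purity \cite{Lau}, and it takes $\delta_{\EE_+}$ to the skyscraper at the origin of $\EE_-\oplus\EE_+^*$. We may thus assume that $\EE_+=0$.

Let $\iota$ be the inclusion of the origin. We claim that there are vector spaces $Q_n$ such that, on $B\Gm$, the map $\iota^!\cF\to\iota^*\cF$ is
\begin{equation}\label{eq:Q}
\bigoplus_{n\geq0}\big(\varepsilon^n:Q_n[-n]\to Q_n[n]\big).
\end{equation}
Given this, the hypothesis says that $Q_n=0$ for $n<j$. The two groups are then $Q_j^*$ and $Q_j$, and the pairing is $\varepsilon^j$ times the natural one.

By purity, $\cF$ is geometrically semisimple \cite{BBD}. The summand supported at the origin gives $Q_0$. So assume that $\cF$ is the intermediate extension from $U=\EE\setminus0$. The stack $U/\Gm$ has finite stabilizers and a projective coarse space, on which a non-zero multiple of $\varepsilon$ is ample. Moreover, $\cF|_U[-1]$ descends to a pure perverse sheaf on it. By the hard Lefschetz theorem \cite{BBD}, $H^*_{\Gm}(U,\cF)$ is a sum of modules $Q_n\otimes k[\varepsilon]/\varepsilon^n$, with $n\geq1$ and $Q_n$ in degree $-n$.

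By contraction, this is the equivariant cohomology of the cone of $\iota^!\cF\to\iota^*\cF$. A constructible complex on $B\Gm$ is determined by its cohomology as a graded $k[\varepsilon]$-module. So this cone is isomorphic to the cone of \eqref{eq:Q}. Finally, $\iota^*\cF$ lies in degrees $\leq-1$ and $\iota^!\cF[1]$ lies in degrees $\geq0$, and the same is true for \eqref{eq:Q}. Both triangles are therefore the truncation triangle of the cone, which proves the claim.
\end{proof}

\begin{cor}\label{cor:perfect}
Let $X$ be tempered and $j\in\{0,1\}$. Then $(a,b)\mapsto\gamma^*(a\,|\,b)$ is a perfect pairing $A_V^j\times A_{V^*}^j\to k\varepsilon^j$.
\end{cor}

\begin{proof}
We may assume that $V$ is irreducible and $A_V^j\neq0$. By parity, $j$ is the lowest degree of $A_V$ and of $A_{V^*}$. By Propositions \ref{prop:deg}(1) and \ref{prop:slice}(3), the two spaces are the groups of Lemma \ref{lem:HL} for the action through $\gamma$. The lemma applies by Proposition \ref{prop:slice}(1) and (2).
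\end{proof}

\subsection{The projective line}\label{sec:P1}
The algebra $A$ does not depend on the curve, so we may study it using any curve. In this subsection $X$ is tempered, $C=\PP^1$ and $\cL=\cO(-\infty)$. Let $\cN_V$ and $\cN_{V,W}$ be the restrictions of $T_V\cP$ and $T_{V,W}\cP$ to the trivial $G$-bundle. They are complexes on $C$ and $C^2$. The stalk of $\cP$ at the trivial bundle is $\Gamma_c(X_0)$, since maps $\PP^1\to X_0$ are constant and $\cL$ has no sections. Let $e_0$ be the least degree with $H_c^{e_0}(X_0)\neq0$.

\begin{lemma}\label{lem:vac}
The complexes $\cN_V$ and $\cN_{V,W}$ have constant cohomology sheaves, which vanish in degrees below $e_0$.
\end{lemma}

\begin{proof}
The stack $\Bun_G(\PP^1)$ is stratified by its points. These are indexed by dominant coweights $\mu$ and have connected automorphism groups. Let $\cK_\mu$ be the extension by zero of the constant sheaf on a stratum. It is equivariant for the action of $\Aut(\PP^1)$, and hence so is $T_V\cK_\mu$. On the product of a stratum with $C$, the cohomology sheaves of $T_V\cK_\mu$ come from $C$. They are lisse because $\Aut(\PP^1)$ is transitive, so they are constant. Thus $T_V\cK_\mu$ is a finite iterated extension of shifts of sheaves $\cK_{\mu'}\boxtimes k_C$. Applying this twice gives the same statement for two legs. Only the restriction of $\cP$ to a quasi-compact open substack enters into $\cN_V$ and $\cN_{V,W}$, and there $\cP$ is a finite iterated extension of shifts of the $\cK_\mu$. So the cohomology sheaves are lisse, hence constant.

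Since $\Delta^*\cN_{V,W}=\cN_{V\otimes W}$, it remains to bound the stalk of $\cN_V$ at $0$ for $V=V_\lambda$. This stalk is the compactly supported cohomology, with coefficients in $\IC_\lambda\langle n_V\rangle$, of
\[\{(x,g):x\in LX\cap(\VV_0[t^{-1}]\oplus t^{-1}\VV_1[t^{-1}]),\ g\in\Gr_G^{\leq\lambda},\ xg\in L^+X\}.\]
Evaluation at $\infty$ maps this space $G$-equivariantly to $X_0$, and the fiber over $x_0$ is $p^{-1}(\EE_-)$. By Braden's theorem \cite{Bra}, the cohomology of this fiber is
\[H_c^*(\EE_-,\cF[-\dim E])\cong\Hom^*(k_{\EE_+},\cF[-\dim E])=\Hom^*(\delta_E,\cF).\]
It vanishes in negative degrees, because $\cF$ and $\delta_E$ are perverse. Equivariant sheaves on $X_0$ are constant, since $H$ is connected. The Leray spectral sequence now gives the bound.
\end{proof}

\begin{prop}\label{prop:bracket}
For $a\in A_V^1$ and $b\in A^1_{V^*}$, put $\kappa(a,b)=\sum_l\{a(v_l),b(v_l^*)\}\in R^0=k$. Then
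\[\kappa(a,b)\,\varepsilon=-\gamma^*(a\,|\,b).\]
Consequently $\kappa:A_V^1\times A_{V^*}^1\to k$ is a perfect pairing.
\end{prop}

\begin{proof}
Choose $0\neq v\in H_c^{e_0}(X_0)$. The invariant vector $\sum_lv_l\otimes v_l^*$ turns $v$ into a class in $H^{e_0}(C,\cN_{V\otimes V^*})$. By Lemma \ref{lem:vac}, this class is $\Delta^*\tilde v$ for a unique $\tilde v\in H^{e_0}(C^2,\cN_{V,V^*})$. Let $\xi_1,\xi_2\in H^2(C^2)$ be the pull-backs of the class of a point, so that $[\Delta]=\xi_1+\xi_2$. Write
\[I_{12},\,I_{21}:H^{e_0+2}(C^2,\cN_{V,V^*})\to H_c^{e_0}(X_0)\]
for the maps induced by $\int_{C^2}\Phi_{12}(a,b)$ and $\int_{C^2}\Phi_{21}(a,b)$.

To compute $I_{12}(\xi_1\tilde v)$, we may first apply $\Phi(b)$ to $\tilde v$ and integrate over the second leg. The result lies in $H^{e_0-1}(C,\cN_V)$, which is zero by Lemma \ref{lem:vac}. So $I_{12}(\xi_1\tilde v)=0$, and likewise $I_{21}(\xi_2\tilde v)=0$. Using \eqref{eq:diag} and then Theorem \ref{thm:comm}, we get
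\[\int_C\Phi\big((a\,|\,b)\big)v=I_{12}\big((\xi_1+\xi_2)\tilde v\big)=(I_{12}-I_{21})(\xi_2\tilde v)=\kappa(a,b)\,v .\]

For $z\in R^2=X^*(\HH)\otimes k$, the operator $\int_C\Phi(z)$ multiplies $v$ by the degree along $C$ of the class $z$ on $X_0\times C$. This degree is zero for characters of $H$, because the $H$-bundle is constant along $C$. The character by which $\Ggr\times\Gm^{\mathrm{rot}}$ acts on $\VV_et^i$ gives the line bundle $\cL^e\otimes\Omega_C^i$, of degree $-(e+2i)$. So the degree of $z$ is $-\gamma^*z/\varepsilon$ in all cases. This proves the formula, and Corollary \ref{cor:perfect} gives perfectness.
\end{proof}

\subsection{The dual group and its symplectic representation}\label{sec:dual}

\begin{proof}[Proof of Theorem \ref{thm:local}]
\emph{Degree zero.} A non-zero $\Gc$-stable ideal of $A^0$ contains the image of some $0\neq a\in A_V^0$. By Corollary \ref{cor:perfect} there is $b$ with $(a\,|\,b)=1$, so the ideal is $A^0$.

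The algebra $A^0$ has countable dimension over the uncountable field $k$, so it has a $k$-point $o$. Let $\Gc_X$ be the stabilizer of $o$. The orbit map gives a homomorphism $A^0\to\cO(\Gc/\Gc_X)$, which is injective because its kernel is a stable ideal. Choose a finitely generated stable subalgebra $A'\subset A^0$ such that the image of $o$ in $\operatorname{Spec}A'$ still has stabilizer $\Gc_X$. Then $\Gc/\Gc_X$ is a dense open orbit in $\operatorname{Spec}A'$. The ideal of its complement generates the unit ideal of $A^0$. We obtain maps $\Gc/\Gc_X\to\operatorname{Spec}A^0\to\Gc/\Gc_X$ whose composition is the identity. The first is then a closed immersion, and hence an isomorphism. By Matsushima's criterion, $\Gc_X$ is reductive.

\emph{Degree one.} As an equivariant $A^0$-module, $A^1$ is induced from its fiber $S_X$ at $o$, and the bracket is induced by an invariant alternating form $\omega$ on $S_X$. If $\omega$ had a non-zero radical, inducing it would give a non-zero $\Gc$-submodule of $A^1$ with zero bracket against $A^1$. This contradicts Proposition \ref{prop:bracket}. The formulas \eqref{eq:mult} follow from Frobenius reciprocity and Proposition \ref{prop:deg}(3).

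\emph{Finiteness.} Filter $A$ by the norm of the highest weight. This filtration is compatible with products, and the $n$-th step of $A^j$, for $j=0,1$, has dimension
\[\phi_j(n)=\sum_{d(\nu)=j,\ |\nu|\leq n}\dim V_{\nu^+}.\]
A dominant $\nu$ with $d(\nu)=1$ can be written, inside a linearity cone, as $\nu_0+\nu_1$ with $d(\nu_0)=0$ and with $\nu_1$ among finitely many generators. Then $\nu^+=\nu_0^++\nu_1^+$, so $\dim V_{\nu^+}\leq\dim V_{\nu_0^+}\dim V_{\nu_1^+}$. Hence $\phi_1(n)\leq c\,\phi_0(n+c)$ for a constant $c$.

Any $l$ independent vectors of $S_X$ lift to elements of $A^1$ that are independent over the domain $A^0$. This gives $l\,\phi_0(n)\leq c\,\phi_0(n+c')$ for some $c'$ and all $n$. Since $\phi_0$ has polynomial growth, $l\leq c$. So $S_X$ is finite-dimensional.
\end{proof}

\subsection{Non-tempered varieties}\label{sec:nontemp}

\begin{prop}\label{prop:nontemp}
If $X$ is not tempered, there are $V$ and $h>0$ such that $\delta\langle h\rangle$ and $\delta\langle-h\rangle$ are retracts of $V\star\delta$.
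\end{prop}

\begin{proof}
Take finitely many generators of the monoids of all linearity cones. Those with $d_G=0$ have $d_H=0$, and so $d\geq0$. Among the others, let $\nu$ maximize $-d/d_G$, and call the maximum $\theta$. Then $-d\leq\theta d_G$ everywhere, and $\theta>0$. Put $\lambda=\nu^+$, $V=V_\lambda$ and $h=-d(\nu)=\theta d_G(\lambda)$.

By Proposition \ref{prop:slice}(2), $\cF$ lies in perverse degrees $[-h,h]$. By Propositions \ref{prop:deg}(2) and \ref{prop:slice}(3), the group $\Hom^{-h}_\HH(\cF,\delta_E)=\Hom({}^pH^h\cF,\delta_E)$ is non-zero. The decomposition theorem makes $\delta_E[-h]$ a direct summand of the non-equivariant complex $\cF$. By self-duality, so is $\delta_E[h]$. The inclusions and projections lift to $\cX$ by Propositions \ref{prop:deg}(1) and \ref{prop:slice}(3). The composition of such lifts lies in $R^0=k$, so it is still the identity.
\end{proof}

\section{Higher period integrals and derivatives of \texorpdfstring{$L$}{L}-functions}\label{sec:global}
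We return to an arbitrary curve $C$.
\begin{itemize}
\item In \S\ref{sec:hecke}, we let $A$ act on the geometric period.
\item In \S\ref{sec:clif}, we prove Theorem \ref{thm:geo}.
\item In \S\ref{sec:formula}, we prove Theorem \ref{thm:arith}.
\end{itemize}

\subsection{Hecke actions}\label{sec:hecke}
We identify $P$ with the complex $\Gamma_c(\Bun_G,\cP\otimes\LL_\sigma)$. By the eigen-property, as in \cite[\S6.2]{LW}, the functor
\begin{equation}\label{eq:functor}
\cK\longmapsto\mathrm{pr}_{C,!}\big(\Phi(\cK)\otimes\LL_\sigma\big)
\end{equation}
sends $V\star\delta$ to $V_\sigma\otimes P$, compatibly with tensor products.

Let $f:\cU\to A^j_\sigma$ be a morphism from a local system of finite rank. It factors through $V_\sigma$ for a finite-dimensional subrepresentation $V\subset A^j$. So it gives a morphism $\cU\otimes P\to k_C\otimes P\langle j\rangle$, that is, an element
\[\Psi(f)\in H^*(C,\cU^*)\otimes\End^*(P)\]
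of total degree $j$. For the product $ff':\cU\otimes\cU'\to A_\sigma^{j+j'}$ we have $\Psi(ff')=\Psi(f)\Psi(f')$. By Poincar\'e duality, each $m\in H^i(C,A^j_\sigma)$ defines an operator $\psi(m)$ on $P$ of degree $i+j-2$ and of parity $|m|=i$. A class $\xi\in H^*(C,k)\subset H^*(C,A^0_\sigma)$ acts by the scalar $\int_C\xi$. Theorem \ref{thm:comm} gives
\begin{equation}\label{eq:rel}
\psi(m)\psi(m')-(-1)^{|m||m'|}\psi(m')\psi(m)=\psi(\{m\cup m'\}).
\end{equation}

Assume now that $X$ is tempered. Fix a geometric point $c_0$ of $C$, and identify the fiber of $A_\sigma$ at $c_0$ with $A$. Taking stalks at $c_0$ gives an algebra homomorphism $\rho:A^0\to\End^0(P)$. For $f:\cU\to A^0_\sigma$, the component of $\Psi(f)$ in $H^0(C,\cU^*)\otimes\End^0(P)$ is $\rho\circ f_{c_0}$. In particular, $\rho$ is invariant under monodromy, so it factors through $\cO(Z_\sigma)$. Also $\rho(\varphi)=\psi([c_0]\otimes\varphi)$ for $\varphi\in A^0$. By \eqref{eq:rel}, these operators commute with $\psi(m)$ for all $m\in H^*(C,A_\sigma^0\oplus A_\sigma^1)$.

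\subsection{The Clifford action}\label{sec:clif}
Let $\fm\subset A^0$ be the ideal of $o$. Given $\tau\in Z_\sigma(k)$, we may identify $A_\sigma$ with $A_\tau$, so that the ideal of $\tau$ becomes $\fm$. Let $P[\fm^n]$ be the subspace killed by $\rho(\fm^n)$. By definition, $P_\tau=\bigcup_nP[\fm^n]$. Each $P[\fm^n]$ is stable under the operators coming from $A^0\oplus A^1$.

\begin{lemma}\label{lem:kill}
For $j=0,1$, the classes in $H^*(C,(\fm^{n+2}A^j)_\tau)$ act by zero on $P[\fm^n]$.
\end{lemma}

\begin{proof}
Since $\Gc_X$ is reductive, each finite-dimensional subrepresentation of $\fm^{n+2}A^j$ lifts along a multiplication map $U^{\otimes(n+2)}\otimes U'\to A^j$, where $U\subset\fm$ and $U'\subset A^j$ are finite-dimensional subrepresentations. The element $\Psi$ attached to this map is a product of $n+3$ factors. As $C$ has cohomological dimension $2$, in each non-zero term of the product at least $n$ of the first $n+2$ factors contribute their $H^0$-component. These components have coefficients in $\rho(\fm)$ and commute with the other factors. So each term kills $P[\fm^n]$.
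\end{proof}

\begin{lemma}\label{lem:darboux}
Let $\widehat A^j$ be the $\fm$-adic completion of $A^j$. There is a $\Gc_X$-equivariant map $\varsigma:S_X\to\widehat A^1$ such that $\{\varsigma(v),\varsigma(v')\}=\omega(v,v')$ for all $v,v'\in S_X$.
\end{lemma}

\begin{proof}
Choose an equivariant section $\varsigma_0$ of $A^1\to S_X$, and extend it $\widehat A^0$-linearly. Since $\omega$ is non-degenerate, $\{\varsigma_0v,\varsigma_0v'\}=\omega(Bv,v')$ for a unique $B\in\End(S_X)\otimes\widehat A^0$. This element is invariant, self-adjoint for $\omega$, and congruent to $1$ modulo $\fm$. Take $\varsigma=\varsigma_0\circ B^{-1/2}$, using the binomial series.
\end{proof}

We fix $\varsigma$ once and for all. If $\Gc_X=\Gc$, it is the identity of $S_X=A^1$.

\begin{proof}[Proof of Theorem \ref{thm:geo}]
(1) Apply \eqref{eq:functor} to Proposition \ref{prop:nontemp} and take a stalk. Then $P\langle h\rangle$ and $P\langle-h\rangle$ are retracts of $V\otimes P$. So $P^i\neq0$ implies $P^{i\pm h}\neq0$.

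(2) The action of $\cO(Z_\sigma)$ is $\rho$. For each $n$, choose an equivariant map $\varsigma_n:S_X\to A^1$ congruent to $\varsigma$ modulo $\fm^{n+2}$. Let $m\in M_\tau$ act on $P[\fm^n]$ by $\psi(\varsigma_n(m))$. By Lemma \ref{lem:kill}, this is independent of $\varsigma_n$ and compatible as $n$ grows. The bracket $\{\varsigma_n(v),\varsigma_n(v')\}$ is congruent to $\omega(v,v')$ modulo $\fm^{n+2}$. So by \eqref{eq:rel} and Lemma \ref{lem:kill}, the supercommutator of $m$ and $m'$ acts by the scalar $\int_C\omega(m\cup m')$. This is the defining relation of $\Cl(M_\tau)$.
\end{proof}

\subsection{The higher period formula}\label{sec:formula}

\begin{proof}[Proof of Theorem \ref{thm:arith}]
Since $P$ is non-zero and bounded above, $X$ is tempered. Since its graded pieces are finite-dimensional, $P=\bigoplus_\tau P_\tau$. By Proposition \ref{prop:deg}(3), the morphisms in $A_V^0$ and $A_V^1$ commute with Frobenius. So $F$ permutes the $P_\tau$ according to its action on $Z_\sigma(k)$, whose fixed points are the Weil reductions. This gives $\tr(F,P)=\sum_\tau z_{\tau,0}$.

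For a Weil reduction $\tau$, the $\varsigma_n$ give maps of Weil local systems. Hence the action of $\Cl(M_\tau)$ on $P_\tau$ is compatible with $F$. We check the conditions of \S\ref{sec:linset} for $M^{i-1}=H^i(C,S_{X,\tau})(1/2)$. The form is non-degenerate by Theorem \ref{thm:local} and Poincar\'e duality. The Euler characteristic formula gives
\[\tfrac12\dim M^0-\dim M^1=(g-1)\dim S_X,\]
so $\dim M^0$ is even. For a local system $\cU$ on $C$, the product formula \cite[\S3.2]{Lau} says that $\det(-F,\Gamma(C,\cU)(1/2))^{-1}$ is the value of the Hecke character of $\det\cU$ at the canonical bundle. This extends to Weil local systems by twisting their irreducible constituents. As $S_{X,\tau}$ is symplectic, the value is $1$. Since $M^1$ is dual to $M^{-1}$, we get $\det(F|M^0)=1$.

Finally, $\sdet(1-q^{-s}F,M_\tau)^{-1}=L(S_{X,\tau},s+1/2)$ by Grothendieck's formula. Proposition \ref{prop:koly} with $Q=P_\tau$ completes the proof.
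\end{proof}

\section{Examples}\label{sec:ex}
By Theorem \ref{thm:local}, finding the $L$-function is a computation with the function $d$.
\begin{itemize}
\item In \S\ref{sec:compare}, we recover the setting of \cite{LW}.
\item In \S\ref{sec:nonsph}, we verify the table of the introduction.
\end{itemize}

\subsection{Strongly tempered spherical varieties}\label{sec:compare}
Hypotheses (a) and (b) of the introduction give an isomorphism of graded $\Gc$-modules $A/(\hbar,\hbar')\cong\Sym K$, with $K$ in degree one. By Proposition \ref{prop:deg}(2), this forces $d(\nu)>0$ for $\nu\neq0$. So $\Gc_X=\Gc$ and $S_X=A^1\cong K$, and our operators are those of \cite{LW}. Without (b), one reads $S_X$ off from \eqref{eq:mult}, as in the next example.

Below, $H$ is often a product of symplectic groups of total rank $l$, modulo the diagonal $\mu_2$. Its coweights form the set $\mathbb Z^l\cup(\frac12+\mathbb Z)^l$. We write $x_1\geq\dots\geq x_l\geq0$ for the coordinates of a dominant $\nu$, arranged in decreasing order. Suppose that $d(\nu)\geq2x_1$, with equality at $\nu_\circ=(\frac12,\dots,\frac12)$. Then $d>0$ away from $0$, and $\nu_\circ$ is the only dominant solution of $d=1$. Hence $\Gc_X=\Gc$ and $S_X=V_{\nu_\circ^+}$.

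\begin{example}
Let $G=\PGSp_6\times\PGSp_4$ and $H=(\Sp_4\times\Sp_2)/\mu_2$. Up to the center, this is one of the spherical pairs of Wan and Zhang \cite{WZ}. For dominant $\nu=(\nu_1,\nu_2;\nu_3)$,
\[d(\nu)=6x_1+4x_2+2x_3-4\nu_1-2\nu_2-4\nu_3\geq2x_1,\]
with equality at $\nu_\circ$. So $S_X$ is the tensor product of the spin representations of $\mathrm{Spin}_7$ and $\mathrm{Spin}_5$, in agreement with \cite{WZ}.
\end{example}

\subsection{Non-spherical varieties}\label{sec:nonsph}
In each case below, $\dim X$ exceeds the dimension of a Borel subgroup of $G$, so $X$ is not spherical.

\begin{example}[Standard $L$-function]
Let $q$ be odd, $G=\SO_{2n+1}$ and $H=\SO_{n+1}$, with $n\geq2$. Then $\dim X=n(3n+1)/2>n(n+1)$. For dominant $\nu$,
\[d(\nu)=\sum_i\big((2n+1-2i)-2(n+1-2i)\big)|\nu_i|=\sum_i(2i-1)|\nu_i|.\]
The only solution of $d=1$ is $(1,0,\dots,0)$. So $S_X$ is the standard representation of $\Sp_{2n}$.
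\end{example}

\begin{example}[Exterior cube $L$-function]
Let $G=\PGL_6$ and $H=(\Sp_4\times\Sp_2)/\mu_2$, so that $\dim X=22>20$. Here $d_G=10x_1+6x_2+2x_3$ and $2d_H\leq8x_1+4x_2+4x_3$. So $d\geq2x_1+2x_2-2x_3\geq2x_1$, with equality at $\nu_\circ$. Thus $S_X$ is the exterior cube of the standard representation of $\mathrm{SL}_6$.
\end{example}

\begin{example}[Spin $L$-function]
Let $G=\PGSp_{10}$ and $H=(\Sp_4\times\Sp_4\times\Sp_2)/\mu_2$, so that $\dim X=32>30$. Here
\[d_G=10x_1+8x_2+6x_3+4x_4+2x_5,\qquad 2d_H\leq8x_1+8x_2+4x_3+4x_4+4x_5.\]
So $d\geq2x_1+2x_3-2x_5\geq2x_1$, with equality at $\nu_\circ$. Thus $S_X$ is the $32$-dimensional spin representation of $\mathrm{Spin}_{11}$.
\end{example}

\end{document}
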